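\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\epsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bII}{\overline{\mathrm{II}}}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Spherical Voronoi partitions on model spaces are stable\\ (but spherical clusters need not be)}
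\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every regular spherical Voronoi partition of $\R^n$, $\S^n$ or $\HH^n$, $n \geq 2$, is stable under all smooth compactly supported perturbations. Milman and Xu obtained this for $n \geq 3$, for M\"obius-flat partitions, and for a restricted class of perturbations. We also show that on a standard bubble, the only volume-preserving perturbations with zero second variation come from isometries. The Voronoi assumption cannot be dropped: we construct an unstable cluster in $\R^3$ with connected cells and spherical interfaces obeying Plateau's laws, which answers a question of Kusner in the negative. Stability is deduced from a sharp Colesanti-type inequality, obtained by realizing the model space as the boundary of a convex set and applying a Bochner identity for bivector fields in its interior.
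\end{abstract}

\section{Introduction}

Let $M^n$, $n \geq 2$, be one of the model spaces $\S^n$, $\R^n$, $\HH^n$, whose curvature is $\kappa = 1,0,-1$, respectively. A $q$-partition $\Omega = (\Omega_i)$ of $M$, $2 \leq q \leq \infty$, is a locally finite family of $q$ disjoint sets of locally finite perimeter, its cells, covering $M$ up to a null set. Its interfaces are $\Sigma_{ij} = \partial^* \Omega_i \cap \partial^* \Omega_j$, and its perimeter is their total area. It is a cluster if $q < \infty$ and all cells but possibly one have finite volume and perimeter. For $q \leq n+2$, the standard partitions are the M\"obius and stereographic images of the Voronoi partition of $\S^n$ by $q$ equidistant points. Those which are clusters are called standard bubbles.

Sullivan \cite[Problem 2]{SM} conjectured that standard bubbles minimize perimeter among clusters with the same volumes. The double bubble in $\R^3$ was settled by Hutchings--Morgan--Ritor\'e--Ros \cite{HMRR}. Milman and Neeman \cite{MN1,MN2} showed that for $q \leq n+1$, minimizers in $\R^n$ and $\S^n$ are \emph{spherical Voronoi} (Definition \ref{def:Voronoi} below), and deduced minimality for up to five bubbles in that range. Recent preprints of Wang \cite{W1,W3} and Z.-F.~Xu \cite{Xu} (see also \cite{Crit}) establish the conjecture on $\R^n$ and $\S^n$ in full. On $\HH^n$, to our knowledge, it is known only for at most two bubbles, and for three in the plane \cite{CF,W1,W2}.

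This work concerns the infinitesimal form of minimality, namely stability. It makes sense for any number of cells, and singles out the configurations which soap films can be expected to form. Kusner \cite[Problem 3]{SM} asked whether a cluster in $\R^3$ must be stable if its interfaces are spherical and obey Plateau's laws. Milman and Xu \cite{MX} gave a partial answer: for $n \geq 3$, a regular spherical Voronoi partition is stable provided that it is \emph{M\"obius-flat}, meaning that some M\"obius image of it in $\S^n$ has totally geodesic interfaces. Their theorem applies to perturbations of the form $L_V u$, where $L_V$ is a certain elliptic operator and $u$ is regular up to the singular strata. That this covers enough perturbations is left open in \cite[Remark 1.4]{MX}, and so is the case $n=2$.

\subsection{Informal presentation of main results}

Our first result removes all three restrictions.
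\begin{quote}\em
For all $n \geq 2$ and $2 \leq q \leq \infty$, every regular spherical Voronoi $q$-partition of $\R^n$, $\S^n$ or $\HH^n$ is stable.
\end{quote}
M\"obius-flatness fails already for very simple clusters. Take the chain of $k \geq 3$ bubbles formed by the unit balls centered at $e_1, 2e_1,\ldots,ke_1$ with flat separating walls. It is regular and spherical Voronoi, but two of its spheres are tangent, which great spheres never are. For standard bubbles in $\R^n$ and $\S^n$, stability also follows from \cite{W3,Xu}. The first result is therefore of most interest for non-standard partitions and on $\HH^n$.

Our second result settles Kusner's question.
\begin{quote}\em
There is an unstable cluster in $\R^3$ with connected cells and spherical interfaces obeying Plateau's laws.
\end{quote}

\subsection{Stability}

We call a partition \emph{regular} if it is so in the sense of \cite[Definition 2.2]{MX}. The main requirement is Plateau's laws: away from a closed set of locally finite $\cH^{n-4}$ measure, the union of the cell boundaries is locally diffeomorphic to a hyperplane, to $\mathbf{Y} \times \R^{n-2}$, or to $\mathbf{T} \times \R^{n-3}$. Here $\mathbf Y$ and $\mathbf T$ are the cones over the vertices of an equilateral triangle and over the edges of a regular tetrahedron.

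For a smooth compactly supported vector field $X$, let $\delta^k_X \Vol$ and $\delta^k_X \Per$ be the $k$-th derivatives at time $0$, along the flow of $X$, of the vector of cell volumes and of the perimeter (both measured in a large compact set). A regular partition is \emph{stationary} if for some $\lambda \in \R^q$ we have $\delta^1_X \Per = \scalar{\lambda,\delta^1_X \Vol}$ for all $X$. It is then \emph{stable} if
\[
\delta^1_X \Vol = 0 \quad \Rightarrow \quad Q(X) := \delta^2_X \Per - \scalar{\lambda,\delta^2_X \Vol} \geq 0 .
\]

\subsection{A Colesanti-type inequality on spherical Voronoi partitions}

Each model space is the boundary of a strictly convex set $K = \{\rho < 0\} \subset \R^{n+1}$, with metric $g = D^2 \rho|_{TM}$:
\begin{equation} \label{eq:rho}
\S^n : \ \rho = \tfrac12 (\|z\|^2 - 1), \qquad
\R^n : \ \rho = \tfrac12 \|x\|^2 - t, \qquad
\HH^n : \ \rho = \tfrac12 (\scalar{z,z}_1 + 1) .
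\end{equation}
Here $z = (x,t) \in \R^n \times \R$, $\|\cdot\|$ is the Euclidean norm, $\scalar{z,z}_1 = \|x\|^2 - t^2$, and in the last case we restrict to $t > 0$. Generalized spheres in $M$ are the sections of $M$ by affine hyperplanes.

\begin{definition} \label{def:Voronoi}
A partition of $M$ with non-empty cells is spherical Voronoi if there are affine functions $\ell_i$ on $\R^{n+1}$ such that, writing $\ell_{ij} = \ell_i - \ell_j$,
\[
\Omega_i = \{ p \in M : \ell_i(p) < \ell_j(p) \ \ \forall j \neq i \}, \qquad |\nabla \ell_{ij}|_g = 1 \ \text{ on } \Sigma_{ij} .
\]
\end{definition}

The spherical Voronoi partitions of \cite[Sections 2 and 7]{MX} are of this form, as is seen from their Voronoi representations (on $\R^n$, substitute $t = \|x\|^2/2$). The regular ones are stationary \cite[Lemmas 2.3 and 2.15]{MX}. Cells need not be connected.

The functions $\ell_i$ also partition $K$, into convex cells with flat faces. We set
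\[
c_{ij} := D\ell_{ij}, \qquad F_{ij} := \{ z \in \R^{n+1} : \ell_i(z) = \ell_j(z) \leq \ell_l(z) \ \ \forall l \}, \qquad m_{ij} := \frac{\cH^n(F_{ij} \cap K)}{\|c_{ij}\|} \in [0,\infty] .
\]

\begin{thm}[Stability] \label{thm:main}
Let $\Omega$ be a regular spherical Voronoi $q$-partition of $M^n \in \{\R^n,\S^n,\HH^n\}$, $n \geq 2$, $2 \leq q \leq \infty$, and let $X$ be a smooth compactly supported vector field. Let $J_{ij} = -J_{ji}$ be real numbers, finitely many of them non-zero, with $\sum_j J_{ij} = (\delta^1_X \Vol)_i$ for all $i$. Then, with the convention $0/0 = 0$,
\begin{equation} \label{eq:main}
Q(X) \geq - \frac{n-1}{n} \sum_{i<j} \frac{J_{ij}^2}{m_{ij}} .
\end{equation}
In particular, taking $J = 0$, $\Omega$ is stable.
\end{thm}

The constant is sharp: equality holds for the unit ball in $\R^n$ when $X(x) = x$ near the ball. Note also that volume may be exchanged at no cost across faces with $m_{ij} = \infty$. Compare the partitions of $\HH^n$ found in \cite{MX} which are stable without any volume constraint.

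\begin{thm}[Equality] \label{thm:equality}
In the setting of Theorem \ref{thm:main}, suppose that $\delta^1_X \Vol = 0$ and $Q(X) = 0$. Then on each interface, $X$ has the same normal component as some Killing field of $M$. If $\Omega$ is a standard bubble, a single Killing field serves for all interfaces.
\end{thm}

For Euclidean double bubbles, quantitative stability estimates are available \cite{CLM,Zh}.

Let us describe the proof and its sources. For a single bubble, stability is the Poincar\'e inequality on the sphere $\Sigma_{12}$. This is the case of the flat body $F_{12} \cap K$ in Colesanti's inequality \cite{Col}, the infinitesimal form of the Brunn--Minkowski inequality. Kolesnikov and Milman \cite{KM} derived Colesanti's inequality from Reilly's formula \cite{Re} by solving a Neumann problem. For a partition, the Neumann problem would be posed on the polyhedral complex $\bigcup F_{ij}$, and its regularity at the low-dimensional faces is the kind of difficulty left open in \cite{MX}. We avoid it by smoothing the complex. The faces carry the Hessian of the convex function $-\min_i \ell_i$, and we replace this function by a smooth one. The gradients along the individual faces then merge into one bivector field, which solves an elliptic problem on a smooth domain. The Bochner term acquires its sign from the Lorentzian signature of a quadratic form, as in Shenfeld and van Handel's proof of the Alexandrov--Fenchel inequality \cite{SvH}.

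The closest precedent is the concavity in the Gram matrix proved by Wang \cite{W3} and Z.-F.~Xu \cite{Xu}. They work with the polyhedral partition of the ball and the weights $m_{ij}$, and apply Brunn--Minkowski-type inequalities on its faces. Lemmas \ref{lem:gauge} and \ref{lem:pointwise} below are a continuous counterpart of the minimization over triangle chains in \cite{Xu}. Their estimates concern $\S^n$, at most $n+2$ cells, and the finite-dimensional family of variations of the functions $\ell_i$.

\subsection{An unstable spherical cluster}

\begin{thm} \label{thm:Kusner}
In each of $\R^3$, $\S^3$ and $\HH^3$ there is a stationary regular cluster which is not stable, although all of its cells are connected and each interface is contained in a generalized sphere.
\end{thm}

Connectedness is essential to the statement, since a cell consisting of two disjoint equal balls is trivially unstable. Our cluster is a thick shell of $24$ bubbles, arranged as the vertices of a snub cube, around a central bubble whose pressure is lower than that of the exterior. Six chains of small bubbles are inserted to enforce Plateau's laws. The mechanism resembles the buckling of planar ``flower'' clusters found by Weaire, Cox and Graner \cite{WCG}.

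We do not claim that the Voronoi property is necessary for stability, and we have no analogue of Theorem \ref{thm:Kusner} for $n \geq 4$. Nor do we address minimality on $\HH^n$, or the Gaussian results of \cite{MX}.

\medskip

Section \ref{sec:prelim} rewrites the index form $Q$. Section \ref{sec:Bochner} contains the Bochner identity in the smooth setting. Theorems \ref{thm:main}, \ref{thm:equality} and \ref{thm:Kusner} are proved in Sections \ref{sec:main}, \ref{sec:equality} and \ref{sec:Kusner}, respectively.

\section{Preliminaries} \label{sec:prelim}

\subsection{The model spaces as convex hypersurfaces}

The symbols $\scalar{\cdot,\cdot}$, $|\cdot|$, $\nabla$, $\dv$ refer to $(M,g)$, and $dV$, $dS$ are its volume and $(n-1)$-dimensional area. The symbols $\|\cdot\|$, $\partial$, $D$, $\Div$ refer to $\R^{n+1}$. The letters $a,b,r,s$ denote coordinate indices in Sections \ref{sec:Bochner}--\ref{sec:equality}, and are summed when repeated.

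In the three cases of (\ref{eq:rho}), define near $M$ the vector field $\nu = z/\|z\|^2$, $\nu = (0,-1)$ and $\nu = z/\scalar{z,z}_1$, respectively. Then $\partial_\nu \rho = 1$. By direct computation, $dV = d\cH^n/\|D\rho\|$, and for tangent fields $X,X'$ we have on $M$:
\begin{equation} \label{eq:structure}
\begin{gathered}
\partial_X X' = \nabla_X X' - \scalar{X,X'} \nu, \qquad \partial_X \nu = \kappa X, \qquad \Div \nu = (n-1)\kappa, \\
D^2\rho(\nu,X) = 0, \qquad D^2\rho(\nu,\nu) = \kappa .
\end{gathered}
\end{equation}
Let $\n_{ij}$ be the unit normal to $\Sigma_{ij}$ pointing from $\Omega_i$ to $\Omega_j$. In a spherical Voronoi partition $\n_{ij} = \nabla \ell_{ij}$. By (\ref{eq:structure}), $\nabla^2 \ell_{ij} = -c_{ij}(\nu) g$, so the principal curvatures of $\Sigma_{ij}$ all equal $k_{ij} = -c_{ij}(\nu)$.

\subsection{The index form}

Let $\Omega$ be a stationary regular partition whose interfaces have constant principal curvatures $k_{ij}$. Write $\Sigma_{ijl}$ for the triple junctions, $\partial \Sigma_{ij} = \bigcup_l \Sigma_{ijl}$, and $\n_{\partial ij}$ for the outer conormal of $\Sigma_{ij}$. On $\Sigma_{ijl}$ the normals $\n_{ij},\n_{jl},\n_{li}$ sum to zero, as do the corresponding curvatures, and
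\[
\n_{\partial ij} = \frac{\n_{il} + \n_{jl}}{\sqrt3}, \qquad \bII_{ij} := \frac{k_{il} + k_{jl}}{\sqrt3} .
\]
Put $f_{ij} = \scalar{X,\n_{ij}}$. Then $(\delta^1_X \Vol)_i = \int_{\Omega_i} \dv X \, dV = \sum_j \int_{\Sigma_{ij}} f_{ij} \, dS$. The second variation formula of Milman and Neeman, as stated in \cite[Theorem 2.9]{MX}, is
\begin{equation} \label{eq:Q0}
Q(X) = Q^0(f) := \sum_{i<j} \left( \int_{\Sigma_{ij}} \big( |\nabla_\Sigma f_{ij}|^2 - (n-1)(\kappa + k_{ij}^2) f_{ij}^2 \big) dS - \int_{\partial \Sigma_{ij}} \bII_{ij} f_{ij}^2 \right) .
\end{equation}

We need a version without junction terms. Given a constant covector $c$ on $\R^{n+1}$ and $p \in M$, define $\xi \in T_pM$ by $\scalar{\xi,e} = c(\nabla_e X)$ for $e \in T_pM$. Let $\xi^\perp$ be the orthogonal projection of $\xi$ onto $T_pM \cap \ker c$, and set
\begin{equation} \label{eq:I}
\cI_X(c) := |\xi^\perp|^2 + c(\nu) \big( c(X) \dv X - c(\nabla_X X) \big) - (n-1) \kappa \, c(X)^2 .
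\end{equation}
This is a continuous function on $M$, since $\xi$ vanishes wherever $c|_{T_pM}$ does. It is supported in $\supp X$.

\begin{lemma} \label{lem:Q}
For a regular spherical Voronoi partition, $Q(X) = \sum_{i<j} \int_{\Sigma_{ij}} \cI_X(c_{ij}) \, dS$.
\end{lemma}
\begin{proof}
On $\Sigma_{ij}$, drop the indices and write $X = X^{\mathbf t} + f \n$. Then $c(X) = f$, $c(\nu) = -k$, $\xi^\perp = \nabla_\Sigma f - k X^{\mathbf t}$, and
\[
\dv X = \dv_\Sigma X^{\mathbf t} + (n-1) k f + \scalar{\nabla_\n X,\n}, \qquad c(\nabla_X X) = \scalar{\xi^\perp,X^{\mathbf t}} + f \scalar{\nabla_\n X,\n} .
\]
Substituting,
\[
\cI_X(c) = |\nabla_\Sigma f|^2 - (n-1)(\kappa + k^2) f^2 - \dv_\Sigma(k f X^{\mathbf t}) .
\]
The fields $k f X^{\mathbf t}$ are bounded and compactly supported, with bounded divergence, so the divergence theorem applies on the interfaces \cite[Lemmas 2.6 and 3.3]{MX}. On $\Sigma_{ijl}$ we have $f_{ij} = -(f_{jl} + f_{li})$ and $\sqrt3 \scalar{X,\n_{\partial ij}} = f_{jl} - f_{li}$. Summing over cyclic permutations of $(i,j,l)$,
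\[
\sum k_{ij} f_{ij} \scalar{X,\n_{\partial ij}} = \frac{1}{\sqrt3} \sum k_{ij} (f_{li}^2 - f_{jl}^2) = \sum \bII_{ij} f_{ij}^2 .
\]
We thus recover (\ref{eq:Q0}).
\end{proof}

This lemma is the only place where the proof of Theorem \ref{thm:main} uses regularity.

\section{Bochner identity for bivector fields on convex domains} \label{sec:Bochner}

Fix $X$ and a bounded open set $U \subset M$ containing $\supp X$. Let $K' \subset K$ be a bounded convex domain with smooth boundary which coincides with $K$ near $\overline U$. Such domains exhaust $K$. Indeed, on $\S^n$ take $K' = K$. Otherwise $K = \{t > \psi(x)\}$ with $\psi$ smooth and convex, and one takes $K' = \{t > \psi(x) + \theta(t)\}$, where $\theta$ is smooth, convex, superlinear, and zero on a long half-line $(-\infty,t_0]$.

Choose a defining function $\varrho$ for $K'$ equal to $\rho$ near $\overline U$, and write $\varrho_a = \partial_a \varrho$. Extend $\nu$ from a neighborhood of $\overline U$ to a neighborhood of $\partial K'$ so that $\partial_\nu \varrho = 1$. Put $d\sigma = d\cH^n/\|D\varrho\|$ on $\partial K'$, so that $d\sigma = dV$ on $U$. We regard $X$ as a field on $\partial K'$, zero outside $U$.

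A \emph{bivector field} is a smooth map $\beta$ from $\overline{K'}$ to the skew-symmetric matrices; we also view it as a $2$-form. Its \emph{divergence} is $Y_s = \partial_a \beta_{as}$. Its \emph{trace} is the tangent field $\varrho_a \beta_{as}$ on $\partial K'$. For a covector $c$, the vector $(\beta c)_a = \beta_{as} c_s$ lies in $\ker c$.

Throughout this section $\Phi \in C^\infty(\overline{K'})$ has positive-definite Hessian $A = D^2 \Phi$, and
\[
\cR(\beta) := A_{rs} \, \partial_a \beta_{br} \, \partial_b \beta_{as} .
\]

\subsection{The choice of bivector field}

\begin{lemma} \label{lem:gauge}
For every bivector field $\beta_0$ there is a bivector field $\beta$ with the same divergence and trace such that the $2$-form $A\beta + \beta A$ is closed.
\end{lemma}
\begin{proof}
The operator $\mathcal A \beta = A \beta + \beta A$ on skew-symmetric matrices is symmetric and positive-definite. Let $\mathcal V$ be the space of $H^1$ one-forms on $K'$ with vanishing normal component on $\partial K'$. As $K'$ is smooth and contractible, the Gaffney--Friedrichs inequality $\|\omega\|_{H^1} \leq C (\|d\omega\|_{L^2} + \|\Div \omega\|_{L^2})$ holds on $\mathcal V$ \cite{Sch}. By the Lax--Milgram lemma there is $\omega \in \mathcal V$ with
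\[
\int_{K'} \big( \mathcal A^{-1} d\omega \cdot d\eta + \Div \omega \, \Div \eta \big) = \int_{K'} \beta_0 \cdot d\eta \qquad \forall \eta \in \mathcal V .
\]
This is a coercive problem with smooth coefficients, data and boundary, so $\omega$ is smooth on $\overline{K'}$ by standard elliptic regularity (see \cite{Sil} for systems of this form).

Since $\int_{K'} \Div \omega = 0$, we may solve $\Delta u = \Div \omega$ with zero Neumann data. Testing with $\eta = du$ gives $\Div \omega = 0$. Hence $\beta := \mathcal A^{-1} d\omega$ satisfies $\int_{K'} (\beta - \beta_0) \cdot d\eta = 0$ for all $\eta \in \mathcal V$. Taking $\eta$ compactly supported shows that $\beta - \beta_0$ has zero divergence. Taking general $\eta$ then shows that its trace, a tangent field, vanishes.
\end{proof}

\begin{lemma} \label{lem:pointwise}
Suppose that $A \beta + \beta A$ is closed, and let $Y$ be the divergence of $\beta$. Then
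\begin{equation} \label{eq:R1}
\cR(\beta) \geq \frac1n A(Y,Y) .
\end{equation}
Moreover, at a point where $A = \eps \, \Id + w \, c \otimes c$ with $\eps > 0$, $w \geq 0$ and $c \neq 0$, we have
\begin{equation} \label{eq:R2}
\cR(\beta) \geq w \, \| D'(\beta c) \|^2 ,
\end{equation}
where $D'$ denotes the derivative in the directions of $\ker c$, with $c$ held constant.
\end{lemma}
\begin{proof}
Choose orthonormal coordinates in which $A = \mathrm{diag}(\lambda_r)$ at the given point, and suspend the summation convention. Then $\cR(\beta) = \sum_{r,a,b} \lambda_r \partial_a \beta_{br} \partial_b \beta_{ar}$. The terms with $a = b$ give
\[
\sum_r \lambda_r \sum_{a \neq r} (\partial_a \beta_{ar})^2 \geq \frac1n \sum_r \lambda_r Y_r^2 ,
\]
because each inner sum has $n$ terms. In the remaining non-zero terms $a,b,r$ are distinct, and we group them by the set $\{a,b,r\}$. Take this set to be $\{1,2,3\}$, and put $x_1 = \partial_1 \beta_{23}$, $x_2 = \partial_2 \beta_{31}$, $x_3 = \partial_3 \beta_{12}$. The group equals $-2P(x)$, where
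\[
P(x) = \lambda_1 x_2 x_3 + \lambda_2 x_3 x_1 + \lambda_3 x_1 x_2 .
\]
In $d(A\beta + \beta A)$ the third derivatives of $\Phi$ cancel by symmetry, so closedness reads
\begin{equation} \label{eq:closed}
(\lambda_2 + \lambda_3) x_1 + (\lambda_3 + \lambda_1) x_2 + (\lambda_1 + \lambda_2) x_3 = 0 .
\end{equation}
Consequently $P(x_1 - t, x_2 - t, x_3 - t) = P(x) + t^2 (\lambda_1 + \lambda_2 + \lambda_3)$ for all $t$. When $t$ is the median of $x_1,x_2,x_3$, the left-hand side is non-positive. Thus $P(x) \leq 0$, proving (\ref{eq:R1}).

For (\ref{eq:R2}), let the third axis be parallel to $c$, so that $\lambda_3 = \eps + w \|c\|^2$ and all other eigenvalues equal $\eps$. By (\ref{eq:closed}),
\[
-2P(x) = -2\lambda_3 x_1 x_2 + (\lambda_3 + \eps)(x_1 + x_2)^2 \geq \lambda_3 (x_1^2 + x_2^2) .
\]
The same holds for every set $\{a,b,3\}$. Adding the terms with $a=b$ and $r=3$, and discarding the other groups, gives $\cR(\beta) \geq \lambda_3 \sum_{a,b \neq 3} (\partial_a \beta_{b3})^2$.
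\end{proof}

\subsection{Boundary computation}

\begin{prop} \label{prop:Reilly}
Suppose that $A = \sum_m w_m \, c_m \otimes c_m$, a finite sum with constant covectors $c_m$ and continuous functions $w_m \geq 0$. If $\beta$ has trace $X$ and divergence $Y$, then
\[
\int_{K'} \cR(\beta) \, dz \leq \sum_m \int_U w_m \, \cI_X(c_m) \, dV + \int_{K'} A(Y,Y) \, dz .
\]
\end{prop}
\begin{proof}
Define $Z_a = A_{rs} ( \beta_{ar} Y_s - \beta_{br} \partial_b \beta_{as} )$. Since $\partial_a A_{rs}$ is totally symmetric and $\beta$ is skew, the derivatives of $A$ do not contribute to $\Div Z$. We obtain the Bochner identity
\begin{equation} \label{eq:Bochner}
\Div Z = A(Y,Y) - \cR(\beta) .
\end{equation}

Extend $X$ by $X_s = \varrho_a \beta_{as}$, and near $\partial K'$ write $\beta_{as} = \nu_a X_s - \nu_s X_a + \gamma_{as}$. Then $\varrho_a X_a = 0$ and $\varrho_a \gamma_{as} = 0$ identically. We have
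\begin{gather*}
\varrho_a Z_a = A(X,Y) - A_{rs} \beta_{br} \partial_b X_s + A_{rs} \varrho_{ab} \beta_{br} \beta_{as} , \\
Y_s = (\Div \nu) X_s + \partial_\nu X_s - \partial_X \nu_s - \nu_s \Div X + \partial_a \gamma_{as} , \\
A_{rs} \beta_{br} \partial_b X_s = A(X,\partial_\nu X) - A(\nu,\partial_X X) + A_{rs} \gamma_{br} \partial_b X_s .
\end{gather*}
The transversal derivative $\partial_\nu X$ therefore cancels in $\varrho_a Z_a$.

If a vector field is tangent to all level sets of $\varrho$, its divergence restricts on $\partial K'$ to the intrinsic divergence with respect to $\sigma$. Thus $\Div X = \dv X$ on $U$. Applying the same fact to the field $A_{rs} X_r \gamma_{as}$, and using the symmetry of $\partial_a A_{rs}$ again,
\[
\int_{\partial K'} A_{rs} X_r \partial_a \gamma_{as} \, d\sigma = - \int_{\partial K'} A_{rs} \gamma_{br} \partial_b X_s \, d\sigma .
\]
Integrating (\ref{eq:Bochner}) now gives
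\[
\int_{K'} \big( A(Y,Y) - \cR(\beta) \big) dz = \sum_m \int_{\partial K'} w_m B(c_m) \, d\sigma ,
\]
where, with $\zeta := \gamma c$,
\begin{align*}
B(c) = {} & (\Div \nu) \, c(X)^2 - c(X) \, c(\partial_X \nu) - c(X) \, c(\nu) \Div X + c(\nu) \, c(\partial_X X) \\
& - 2 c(\partial_\zeta X) + D^2 \varrho(\beta c,\beta c) .
\end{align*}
Note that $\zeta$ is tangent to $\partial K'$, that $c(\zeta) = 0$, and that $\beta c = c(X) \nu - c(\nu) X + \zeta$.

On $\partial K' \setminus U$, the field $X$ and its tangential derivatives vanish. There $B(c) = D^2\varrho(\zeta,\zeta) \geq 0$ by convexity. On $U$, (\ref{eq:structure}) gives
\begin{gather*}
c(\partial_X X) = c(\nabla_X X) - c(\nu) |X|^2, \qquad c(\partial_\zeta X) = \scalar{\xi^\perp,\zeta} - c(\nu) \scalar{\zeta,X}, \\
D^2\rho(\beta c,\beta c) = \kappa \, c(X)^2 + |\zeta - c(\nu) X|^2 .
\end{gather*}
Substituting and comparing with (\ref{eq:I}), we find
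\[
B(c) = |\zeta - \xi^\perp|^2 - \cI_X(c) \geq - \cI_X(c) . \qedhere
\]
\end{proof}

\section{Colesanti-type inequality on spherical Voronoi partitions} \label{sec:main}

We now prove Theorem \ref{thm:main}. We may assume that the right-hand side of (\ref{eq:main}) is finite.

\subsection{Smoothing the polyhedral complex}

Fix $U$ as in Section \ref{sec:Bochner}. Let $I$ be a finite set of labels containing those of all cells meeting $U$ and those occurring in the support of $J$. From now on labels range over $I$, and $F_{ij}$ is defined using these labels only; this can only increase $m_{ij}$. Let $P_i = \{ z \in \R^{n+1} : \ell_i(z) < \ell_j(z) \ \forall j \in I \setminus \{i\} \}$. These sets are convex, and $P_i \cap U = \Omega_i \cap U$ up to a null set.

Since all cells are non-empty, each $\ell_{ij}$ changes sign on $M$. Hence the hyperplane $\{\ell_{ij} = 0\}$ meets $K$ and is transversal to $M$. For distinct $i,j,l$, the hyperplanes $\{\ell_{ij} = 0\}$ and $\{\ell_{il} = 0\}$ are different. Otherwise one of $\ell_i,\ell_j,\ell_l$ would be a convex combination of the other two, and its cell would be empty. So the set $\{\ell_i = \ell_j = \ell_l\}$ has codimension at least two, and meets $M$ in a set of zero area. In particular, $F_{ij} \cap U = \Sigma_{ij} \cap U$ up to a set of zero area.

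Let $\mu_{ij} = \cH^n|_{F_{ij}} / \|c_{ij}\|$ and $\Phi_0 = -\min_i \ell_i$. In the sense of distributions,
\begin{equation} \label{eq:Hess}
D 1_{P_i} = -\sum_{j \neq i} c_{ij} \, \mu_{ij}, \qquad D^2 \Phi_0 = \sum_{i<j} c_{ij} \otimes c_{ij} \, \mu_{ij} .
\end{equation}
Let $\varphi_\eps \geq 0$ be a standard mollifier supported in the ball of radius $\eps$. The function $\Phi_\eps = \Phi_0 * \varphi_\eps + \frac{\eps}{2} \|z\|^2$ has Hessian
\[
A_\eps = \eps \, \Id + \sum_{i<j} w^\eps_{ij} \, c_{ij} \otimes c_{ij}, \qquad w^\eps_{ij} = \mu_{ij} * \varphi_\eps \geq 0 .
\]
This is of the form required in Proposition \ref{prop:Reilly}, since $\Id = \sum_a dz_a \otimes dz_a$.

Choose $K'$ so large that it meets every $P_i$, and that $\mu_{ij}(K') > 0$ whenever $J_{ij} \neq 0$. Then $\mu_{ij}(\partial K') = 0$. For $h \in C(\overline{K'})$ and $h' \in C_c(U)$ we have, as $\eps \to 0$,
\begin{equation} \label{eq:limits}
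\int_{K'} h \, w^\eps_{ij} \, dz \to \int_{K'} h \, d\mu_{ij}, \qquad \int_U h' w^\eps_{ij} \, dV \to \int_{\Sigma_{ij}} h' \, dS .
\end{equation}
The first limit is weak convergence. For the second, replace $F_{ij}$ by its whole hyperplane and mollify. The result is $\chi^\eps_{ij}(\ell_{ij})$, where $\chi^\eps_{ij}$ is an approximate identity on $\R$, and $0 \leq w^\eps_{ij} \leq \chi^\eps_{ij}(\ell_{ij})$. For small $\eps$, the upper bound is attained near any given point of the relative interior of $F_{ij}$, and $w^\eps_{ij} = 0$ near any given point outside $F_{ij}$. The relative boundary of $F_{ij}$ meets $M$ in a set of zero area. The limit now follows from the coarea formula on $M$, using transversality and $|\nabla \ell_{ij}| = 1$ on $\Sigma_{ij}$.

\subsection{Prescribing the flux through the faces}

The following lemma is where the volume constraint enters.

\begin{lemma} \label{lem:flux}
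For every $\eta > 0$ there is a bivector field $\beta_0$ with trace $X$ whose divergence $Y$ satisfies
\[
\sum_{i<j} \int_{K'} c_{ij}(Y)^2 \, d\mu_{ij} \leq \sum_{i<j} \frac{J_{ij}^2}{\mu_{ij}(K')} + \eta .
\]
\end{lemma}
\begin{proof}
In the Hilbert space $\mathcal L = \bigoplus_{i<j} L^2(K',\mu_{ij})$, let $\mathcal L_0$ consist of the elements $(c_{ij}(\Div \alpha))$, where $\alpha$ is a bivector field compactly supported in $K'$. We claim that every $h \in \mathcal L_0^\perp$ has the form $h_{ij} = y_i - y_j$ with $y \in \R^I$.

Indeed, orthogonality says that the measure-valued one-form $\sum_{i<j} h_{ij} c_{ij} \mu_{ij}$ is closed in $K'$. As $K'$ is convex, it equals $Du$ for a distribution $u$. This distribution is a locally integrable function, because its derivative is a measure. It is constant, say equal to $-y_i$, on each convex set $P_i \cap K'$. The claim follows from (\ref{eq:Hess}).

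Now take any bivector field $\beta_1$ with trace $X$, for instance a smooth extension of $\nu_a X_s - \nu_s X_a$, and let $Y_1$ be its divergence. By skew-symmetry, $\Div Y_1 = 0$ in $K'$ and $D\varrho(Y_1) = -\dv X$ on $\partial K'$. The divergence theorem on $P_i \cap K'$ gives
\[
\sum_{j \neq i} \int_{K'} c_{ij}(Y_1) \, d\mu_{ij} = \int_{\Omega_i} \dv X \, dV = \sum_{j \neq i} J_{ij} .
\]
Thus $\big( c_{ij}(Y_1) - J_{ij}/\mu_{ij}(K') \big)$ is orthogonal to every $(y_i - y_j)$, and so lies in the closure of $\mathcal L_0$. Take $\beta_0 = \beta_1 - \alpha$ for a suitable $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\beta_0$ and $Y$ be as in Lemma \ref{lem:flux}, and put $\mathcal E = \sum_{i<j} \int_{K'} c_{ij}(Y)^2 d\mu_{ij}$. For each $\eps$, let $\beta_\eps$ be given by Lemma \ref{lem:gauge} with $A = A_\eps$, and let $\cR_\eps$ be the corresponding $\cR(\beta_\eps)$. The trace $X$ and the divergence $Y$ of $\beta_\eps$ do not depend on $\eps$. By (\ref{eq:limits}), $\int_{K'} A_\eps(Y,Y) \to \mathcal E$. By (\ref{eq:limits}) and Lemma \ref{lem:Q}, the integral over $U$ in Proposition \ref{prop:Reilly} tends to $Q(X)$. Together with (\ref{eq:R1}), this yields
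\begin{equation} \label{eq:sandwich}
\frac1n \mathcal E \leq \liminf_{\eps \to 0} \int_{K'} \cR_\eps \leq \limsup_{\eps \to 0} \int_{K'} \cR_\eps \leq Q(X) + \mathcal E .
\end{equation}
Hence $Q(X) \geq -\frac{n-1}{n} \mathcal E$. Let $\eta \to 0$, and then let $K'$ exhaust $K$.
\end{proof}

\section{The equality case} \label{sec:equality}

For a constant skew-symmetric matrix $\beta$, the affine vector field $Z_s = \rho_a \beta_{as}$ annihilates $\rho$. Its flow preserves $M$ and $D^2\rho$, so $Z$ is a Killing field. Its normal component on $\Sigma_{ij}$ is $D\rho(\beta c_{ij})$, and $\beta c_{ij}$ can be any vector in $\ker c_{ij}$.

\begin{proof}[Proof of Theorem \ref{thm:equality}]
\emph{A single interface.} Fix a non-empty $\Sigma_{ij}$ and write $c = c_{ij}$. We must find $v \in \ker c$ with $f_{ij} = D\rho(v)$ on $\Sigma_{ij}$. Such a $v$ is determined by the values of $D\rho(v)$ on any open piece of $\Sigma_{ij}$. Indeed, if these values vanish, then $v$ is tangent to that piece, which contains no segments, so $v = 0$.

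Use the notation of Section \ref{sec:main}, with $J = 0$ and $U$ meeting $\Sigma_{ij}$. By Lemma \ref{lem:flux} and (\ref{eq:sandwich}), there are $\eps_k \to 0$ and bivector fields $\beta_k$ with trace $X$, satisfying Lemma \ref{lem:pointwise} for $A_{\eps_k}$, such that $\int_{K'} \cR(\beta_k) \to 0$.

Let $G$ be a bounded, relatively open, convex subset of $\{\ell_{ij} = 0\}$ which meets $U$ and whose closure lies in the relative interior of $F_{ij}$. Let $G_\tau$ be the intersection with $K'$ of the orthogonal translate of $G$ to $\{\ell_{ij} = \tau\}$. For small $\eps$ and $\tau$ we have $A_\eps = \eps \, \Id + \chi_{ij}^\eps(\tau) \, c \otimes c$ on $G_\tau$. By (\ref{eq:R2}) and Fubini's theorem, there are $\tau_k \to 0$ with
\[
\int_{G_{\tau_k}} \|D'(\beta_k c)\|^2 \, d\cH^n \to 0 .
\]
The convex sets $G_{\tau_k}$ are uniformly bounded and contain balls of a fixed radius, so their Poincar\'e and trace constants are uniformly bounded. Hence $\|\beta_k c - v_k\|_{L^2(\partial G_{\tau_k})} \to 0$, where $v_k \in \ker c$ is the mean of $\beta_k c$ on $G_{\tau_k}$.

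On $U$ we have $D\rho(\beta_k c) = c(X)$. Therefore $c(X) - D\rho(v_k) \to 0$ in $L^2(U \cap \partial G_{\tau_k})$. By the injectivity noted above, the $v_k$ are bounded, and a limit point $v$ satisfies $f_{ij} = D\rho(v)$ on $G \cap U$. Letting $G$ and $U$ increase, the same $v =: v_{ij}$ serves on all of $\Sigma_{ij}$. This proves the first assertion.

\emph{Triple junctions.} Being the normal component of a Killing field, $f_{ij}$ solves the Jacobi equation $\Delta_\Sigma f_{ij} + (n-1)(\kappa + k_{ij}^2) f_{ij} = 0$. By stability and $Q(X) = 0$, the polarization $Q(X,X')$ vanishes whenever $\delta^1_{X'} \Vol = 0$. Any $X'$ supported near a point of $\Sigma_{ijl}$ can be made volume-preserving by adding fields supported in the interiors of the three interfaces. By the Jacobi equation, these additions do not affect $Q(X,X')$. Integrating (\ref{eq:Q0}) by parts, we find on $\Sigma_{ijl}$ that the cyclic sum $\sum (\nabla_{\n_{\partial ij}} f_{ij} - \bII_{ij} f_{ij}) \n_{ij}$ vanishes. So its three coefficients have a common value $\vartheta$. These are the conformal boundary conditions of \cite{MN1,MX}.

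At $p \in \Sigma_{ij}$, the $\nu$-component of $v_{ij}$ is $D\rho(v_{ij}) = f_{ij}$. By (\ref{eq:structure}), its component in $T_pM$ is the gradient of the function $D\rho(v_{ij})$. Using also $c_{ij}(v_{ij}) = 0$,
\[
v_{ij} = \nabla_\Sigma f_{ij} + k_{ij} f_{ij} \n_{ij} + f_{ij} \nu .
\]
At a point of $\Sigma_{ijl}$, let $\mathbf k$ be the vector in the normal plane of the junction whose inner products with $\n_{ij},\n_{jl},\n_{li}$ are $k_{ij},k_{jl},k_{li}$. Then $\mathbf k = k_{ij} \n_{ij} + \bII_{ij} \n_{\partial ij}$, and so
\[
v_{ij} = \nabla_{\Sigma_{ijl}} f_{ij} + \vartheta \, \n_{\partial ij} + f_{ij} (\mathbf k + \nu) .
\]
The $f_{ij}$ and the conormals sum cyclically to zero. Hence $v_{ij} + v_{jl} + v_{li} = 0$.

\emph{Standard bubbles.} Here all interfaces and triple junctions are non-empty, so $v_{ij} = v_{iq} - v_{jq}$, where $v_{qq} = 0$. The relations $c_{ij}(v_{ij}) = 0$ give $c_{iq}(v_{jq}) + c_{jq}(v_{iq}) = 0$ for all $i,j < q$.

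The functions $\ell_{iq}$, $i<q$, are linearly independent. This is clear for the equidistant Voronoi partition of $\S^n$, and M\"obius maps and stereographic projections multiply them by a common positive function. They also have a common zero in $\R^{n+1}$ by \cite[Section 7]{MX}: in the notation used there, it is $\xi$ on $\S^n$, $(\theta,\eta)$ on $\R^n$, and $(\underline\xi,1)/\xi_0$ on $\HH^n$, where $\xi_0 > 0$ for clusters. So the covectors $c_{iq}$ are linearly independent.

Completing them to a basis, we find a skew-symmetric $\beta$ with $\beta c_{iq} = v_{iq}$ for all $i<q$. The associated Killing field has normal component $f_{ij}$ on every $\Sigma_{ij}$.
\end{proof}

\section{An unstable spherical cluster} \label{sec:Kusner}

We now prove Theorem \ref{thm:Kusner}, working first in $\R^3$. For $u(x) = -\frac k2 |x|^2 + \scalar{c,x} + b$, put
\[
N(u) := |c|^2 + 2kb = |\nabla u|^2 + 2ku .
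\]
Call two such functions $u,u'$ \emph{compatible} if $N(u-u') = 1$. Then $\{u = u'\}$ is a sphere or a plane, on which $|\nabla u - \nabla u'| = 1$.

Our partitions assign each point to the largest of finitely many functions $u_a$ of this form, some of which compete only in part of $\R^3$. The maximizers at $x$ are called \emph{active} at $x$. If they are pairwise compatible, their gradients at $x$ are the vertices of a regular simplex with unit edges. The boundary near $x$ is then diffeomorphic to a plane, to $\mathbf Y \times \R$ or to $\mathbf T$, with Plateau's angles. Moreover $\n_{ab} = \nabla u_b - \nabla u_a$ and $k_{ab} = k_a - k_b$. If this holds at every point, the partition is regular, and it is stationary by \cite[Lemma 2.3]{MX}. The same is true of the partition into the connected components of its cells.

\subsection{A cone with a concave central cell}

Let $c_1,\ldots,c_{24}$ be the vertices of a snub cube with unit edges, centered at the origin. Its faces are $32$ equilateral triangles and $6$ squares. Each vertex lies in one square and four triangles, and the rotation group is transitive on the squares. The circumradius is $R = 1.34371\ldots$. Put
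\[
h = \sqrt{R^2 - 1/2}, \qquad r_* = \sqrt{R^2 - 1}, \qquad u_i = \scalar{c_i,x}, \qquad u_* = \max_{1 \leq i \leq 24} u_i, \qquad u_0 = \tfrac12 (|x|^2 + r_*^2) .
\]
The number $h$ is the distance from the origin to the squares, which are the nearest faces, so $u_* \geq h|x|$. The functions $u_i,u_j$ are compatible whenever $c_ic_j$ is an edge. Since $u_i - u_0 = \frac12 (1 - |x - c_i|^2)$, each $u_i$ is compatible with $u_0$.

On the sphere $|x| = r_*$ we have $u_0 = r_*^2 < h r_* \leq u_*$. Let $\Omega'$ be the partition defined by $u_0,\ldots,u_{24}$, where $u_0$ competes only in $\{|x| < r_*\}$. Its central cell $\Omega'_0$ is bounded and star-shaped, and the other cells are convex cones with $\overline{\Omega'_0}$ removed.

For a square $S$, let $e_S$ be the unit vector towards its center. The active functions are pairwise compatible except on the six half-lines
\[
\Lambda_S = \{ s e_S : s \geq h - 1/\sqrt2 \} ,
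\]
along which four flat walls meet. We have $k_{ij} = 0$ and $k_{i0} = 1$ for $i,j \geq 1$. For fields supported away from the half-lines, we define $Q^0$ by (\ref{eq:Q0}).

\begin{lemma} \label{lem:negative}
There is a smooth compactly supported vector field $X$, vanishing near the half-lines $\Lambda_S$, whose normal components $f$ on $\Omega'$ satisfy $\delta^1_X \Vol = 0$ and $Q^0(f) < 0$.
\end{lemma}
\begin{proof}
Fix two different squares $S_+,S_-$. Let $y_i = \pm 1$ if $c_i \in S_\pm$, and let $y_i = 0$ for all other labels, including $0$. Take $f_{ij} = \eta \, (y_i - y_j)$, where $\eta : \R^3 \to [0,1]$ is smooth, compactly supported, invariant under the rotations of the snub cube, and zero near the endpoints of the half-lines.

As $y$ is constant on each square, $f$ vanishes near all $\Lambda_S$. Near any other point, the gradients of the active functions are affinely independent, so the equations $\scalar{X,\nabla u_j - \nabla u_i} = f_{ij}$ have a smooth local solution. A partition of unity gives a field $X$ with normal components $f$, vanishing near the half-lines.

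The interfaces have quadratic area growth at the endpoints of the half-lines and at infinity. Using logarithmic cutoffs, we may thus let $\eta \to 1$ pointwise away from the endpoints, while $\int |\nabla \eta|^2 dS \to 0$. On the arc $\Sigma_{0ij}$, whose length we denote by $L_{ij}$, we have $\bII_{ij} = 2/\sqrt3$ and $\bII_{i0} = \bII_{j0} = -1/\sqrt3$. The other junctions are flat. Therefore
\begin{equation} \label{eq:limitQ}
Q^0(f) \to -2 \sum_i y_i^2 \, \cH^2(\Sigma_{i0}) + \frac{1}{\sqrt3} \sum_{\text{edges } ij} L_{ij} \big( y_i^2 + y_j^2 - 2 (y_i - y_j)^2 \big) .
\end{equation}

Let us compute $L_{ij}$. The arc lies on the circle $|x - c_i| = |x - c_j| = 1$. This circle has radius $\sqrt3/2$ and is centered at the midpoint $b$ of the edge, where $|b| = \sqrt{R^2 - 1/4}$. Let $o$ be the center of an adjacent face and $\alpha = |o - b|$ its apothem. The triangle with vertices $0,o,b$ has a right angle at $o$, and one endpoint of the arc lies on $[0,o]$. The part of the arc between this endpoint and $[0,b]$ therefore subtends at $b$ the angle $\arcsin(2\alpha/\sqrt3) - \arcsin(\alpha/|b|)$. For a triangle and for a square, respectively, this angle is
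\[
\psi_3 = \arcsin \frac13 - \arcsin \frac{1}{2\sqrt3 |b|} = 0.1062\ldots, \qquad \psi_4 = \arcsin \frac{1}{\sqrt3} - \arcsin \frac{1}{2|b|} = 0.2029\ldots .
\]
So $L_{ij} = \frac{\sqrt3}{2} (\psi_3 + \psi_4)$ for an edge of a square, and $L_{ij} = \sqrt3 \, \psi_3$ for the other edges.

Each of $S_\pm$ has $4$ edges of its own, on which the bracket in (\ref{eq:limitQ}) equals $2$. Each also has $12$ edges leaving it. On these the bracket equals $-1$, or $-6$ if the edge joins $S_+$ to $S_-$. Dropping the area term, the limit in (\ref{eq:limitQ}) is at most
\[
\frac{2}{\sqrt3} \left( 8 \cdot \frac{\sqrt3}{2} (\psi_3 + \psi_4) - 12 \sqrt3 \, \psi_3 \right) = 8 (\psi_4 - 2 \psi_3) < 0 .
\]
Fix $\eta$ with $Q^0(f) < 0$.

It remains to correct the volumes. The first variation of the volume of $\Omega'_0$ vanishes, by the symmetry of $\eta$. The edge graph of the snub cube is connected, so the other variations can be cancelled by a field $X'$ supported near compact subsets of the interiors of the flat walls. For large $\lambda$, the field $\lambda^{-2} X'(\cdot/\lambda)$ has the same first variation of volume. Its support is disjoint from that of $X$, and it contributes $O(\lambda^{-4})$ to $Q^0$. Adding it to $X$ completes the proof.
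\end{proof}

\subsection{Closing the cluster and restoring Plateau's laws}

Let $\mathcal N$ be the union of six thin closed circular cones with apex $0$ and axes $\R_+ e_S$. We take them so thin that they meet only at $0$, that they avoid the support of the normal components of $X$, and that in the cone around $e_S$ only vertices of $S$ attain $u_*$ (except at $0$).

For $T > 1$, put $u_\infty(x) = T u_0(x/T)$. This function is compatible with $u_1,\ldots,u_{24}$, and $u_\infty < u_*$ on the sphere $|x| = T r_*$. We let it compete in $\{|x| > T r_*\}$; it will define the exterior cell.

Fix a square $S$, write $e = e_S$, and put
\[
w_{s,r}(x) = \frac{r^2 - |x - se|^2}{2\sqrt2 \, r} .
\]
A direct computation gives $N(w_{s,r}) = \frac12$, and
\begin{gather}
N(w_{s,r} \pm w_{s',r'}) = 1 \quad \text{if} \quad (s - s')^2 = r^2 + r'^2, \label{eq:orth} \\
u_0 = h \scalar{e,x} - w_{h,1/\sqrt2}, \qquad u_\infty = h \scalar{e,x} - w_{Th,T/\sqrt2} . \label{eq:caps}
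\end{gather}
For a small $r > 0$ and a large integer $L$, set
\[
s_m = h - \sqrt{1/2 + r^2} + (m-1) \sqrt2 \, r, \qquad u_{S,m} = h \scalar{e,x} + w_{s_m,r} \qquad (1 \leq m \leq L) .
\]
Define $T$ by $s_L = Th + \sqrt{T^2/2 + r^2}$, so that $T \to \infty$ as $L \to \infty$. We choose $r$ so small that the balls $B_m = B(s_m e,r)$ have closures inside $\mathcal N \setminus \{0\}$. We then choose $L$ so large that $\supp X \subset \{|x| < T r_*\}$.

Let $\Omega$ be the partition defined by $u_0,\ldots,u_{24}$, $u_\infty$, and the functions $u_{S,m}$ of all six squares.

\begin{lemma} \label{lem:Plateau}
If $r$ is small enough, then at every point the active functions of $\Omega$ are pairwise compatible.
\end{lemma}
\begin{proof}
For $c_i \in S$, the vector $c_i - he$ is orthogonal to $e$ and has squared length $1/2$. So $u_{S,m}$ is compatible with $u_i$. By (\ref{eq:orth}) and (\ref{eq:caps}), consecutive terms of the sequence $u_0, u_{S,1},\ldots,u_{S,L},u_\infty$ are compatible. We check that no other pair involving some $u_{S,m}$ can be active together.

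Averaging over the vertices of $S$ gives $u_* \geq h \scalar{e,x}$. Hence $u_{S,m}$ is active only in $\overline{B_m}$. This excludes the vertices outside $S$ and the chains of the other squares. It also excludes non-consecutive terms of the same chain, since $2\sqrt2 \, r > 2r$.

By (\ref{eq:caps}), $u_0$ is inactive in the open ball $B(he,1/\sqrt2)$. For $m \geq 2$ and small $r$, this ball contains $\overline{B_m} \cap \{|x| < r_*\}$, because
\[
s_2 - r = h - \tfrac{1}{\sqrt2} + (\sqrt2 - 1) r - O(r^2) > h - \tfrac{1}{\sqrt2}, \qquad r_* + 2r < h + \tfrac{1}{\sqrt2} .
\]
Likewise, $u_\infty$ is inactive in $B(The,T/\sqrt2)$. This ball contains $\overline{B_m} \cap \{|x| > T r_*\}$ for $m \leq L-1$, because $s_{L-1} + r < T(h + 1/\sqrt2)$ and $T r_* - 2r > T(h - 1/\sqrt2)$.

Finally, $u_0$ and $u_\infty$ never compete at the same point. Two non-adjacent vertices can both attain $u_*$ only on an axis $\R_+ e_S$, the origin included. At a point $se$ of the axis, $u_0$ exceeds $u_*$ if $s < h - 1/\sqrt2$, and $u_\infty$ does if $s > T(h + 1/\sqrt2)$. The remaining segment is covered by the open balls $B_m$, and there some $u_{S,m}$ exceeds $u_* = hs$. So no $u_i$ with $1 \leq i \leq 24$ is active on an axis.
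\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kusner}]
Replace the cells of $\Omega$ by their connected components. These are finite in number, being components of semialgebraic sets, and exactly one is unbounded. By Lemma \ref{lem:Plateau}, the result is a stationary regular cluster whose interfaces lie on spheres and planes.

The cluster coincides with $\Omega'$ in $\{|x| < T r_*\} \setminus \mathcal N$, and the normal components of $X$ are supported there. For $0 \leq i \leq 24$, the part of the original cell $\Omega_i$ outside $\mathcal N$ is a union of radial intervals over a connected set of directions. It therefore lies in a single component. So $X$ preserves the volume of every component to first order. By (\ref{eq:Q0}) and Lemma \ref{lem:negative}, $Q(X) < 0$.

For $\S^3$ and $\HH^3$, consider the same sets in the metric $(1 + t|x|^2/4)^{-2} dx^2$, which has constant curvature $t$, with $|t|$ small. The angles are unchanged. The interfaces become generalized spheres of curvature $k_{ab} + \frac t2 (u_b(0) - u_a(0))$, so the cluster remains stationary. The quantities $Q$ and $\delta^1 \Vol$ depend continuously on $t$. Fix finitely many fields supported in the interiors of the interfaces whose first variations span all volume variations. Adding to $X$ a combination of these with coefficients $O(t)$ restores $\delta^1 \Vol = 0$, and keeps $Q < 0$ for small $|t|$. Rescaling the metric concludes the proof.
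\end{proof}

\begin{remark}
One can see directly where the Voronoi property fails. Although $u_0$ defines the central cell, it also exceeds $u_\infty$ near infinity, since $k_0 = -1 < -1/T = k_\infty$. In other words, the central bubble has lower pressure than the exterior.
\end{remark}

\end{document}
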